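\documentclass[10pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremst𝗒le{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\K}{\mathbf K}
\newcommand{\Kf}{\mathbf K_{\mathrm{for}}}
\newcommand{\m}{\mathfrak m}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
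\newcommand{\cC}{\mathcal C}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}
\title[Topological algebraicity of quasianalytic germs]{Local Topological Algebraicity of
Quasianalytic Functions and Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that every function germ in a quasianalytic Denjoy--Carleman class is topologically
equivalent to a polynomial, in any number of variables and with no restriction on its
singularities. The same holds for every \(C^\infty\) germ definable in a polynomially bounded
o-minimal structure, and this property characterizes polynomial boundedness. In particular, every
quasianalytic set is locally ambient homeomorphic to a real algebraic set. This extends theorems of
Mostowski and of Bilski, Parusi\'nski, and Rond to classes in which Weierstrass preparation fails.
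We also show that the topological type of such a germ depends only on the formal equivalence class
of its Taylor series, even when the germs being compared come from different classes.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A theorem of Mostowski states that every germ of an analytic set is ambient homeomorphic to a germ
of an algebraic set \cite{Mos}. Bilski, Parusi\'nski, and Rond proved that every analytic function
germ is topologically equivalent to a polynomial \cite{BPR}; see \cite{BKPR} for approximation to
arbitrary order. Whitney's example shows that the homeomorphism cannot in general be replaced by a
smooth change of coordinates \cite{Whi}. Some hypothesis on the function is also necessary, since
every closed set is the zero set of a \(C^\infty\) function.

The natural hypothesis beyond analyticity is quasianalyticity. Quasianalytic classes admit
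resolution of singularities \cite{BM} and generate o-minimal structures \cite{RSW}, so their zero
sets are triangulable. A triangulable germ must satisfy many further conditions in order to be
algebraic, beginning with the evenness of the Euler characteristic of its link \cite{Sul,MP}. Nowak
extended results on Euler characteristics of links to smooth functions definable in polynomially
bounded structures \cite{Now}. To our knowledge, it has remained open whether quasianalytic
functions give rise to local topological types that polynomials do not. Finite determinacy
\cite{Kuo} answers this for isolated critical points. In the nonisolated case, the arguments of
\cite{Mos,BPR,BKPR} rest on Weierstrass preparation, and both division and preparation fail in
quasianalytic classes \cite{Chi,ABBNZ,PR}.

We show that no new topological types occur. Let \(\cR\) be an o-minimal expansion of the real
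field. \emph{Definable} always means definable with parameters. Recall that \(\cR\) is
\emph{polynomially bounded} if every definable function \(\R\to\R\) is \(O(x^N)\) at infinity for
some \(N\). A germ is \emph{smooth} if it has a \(C^\infty\) representative, and \(\hat f\) denotes
the Taylor series of \(f\) at the origin.

\begin{theorem}\label{thm:main}
Let \(\cR\) be polynomially bounded, let \(f_1,\ldots,f_s:(\R^n,0)\to(\R,0)\) be smooth definable
germs, and let \(k\ge1\). There are polynomials \(g_1,\ldots,g_s\), with \(g_j\) having the same
\(k\)-jet as \(f_j\), and a germ of a definable homeomorphism \(h:(\R^n,0)\to(\R^n,0)\) such that
\begin{equation}\label{eq:main}
 f_1=g_1\circ h,\qquad \sgn f_j=\sgn(g_j\circ h)\quad(1\le j\le s).
\end{equation}
\end{theorem}

For the structure generated by restricted analytic functions, this recovers topological
algebraicity of real analytic sets and functions. To state the classical quasianalytic case, let
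\(M=(M_i)_{i\ge0}\) be a nondecreasing logarithmically convex sequence with \(M_0=1\). The
Denjoy--Carleman class \(C^M\) consists of the smooth germs satisfying
\(|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!\,M_{|\alpha|}\) on a neighborhood of the origin,
for some \(C\) and all \(\alpha\). It is quasianalytic when
\(\sum_i M_i/((i+1)M_{i+1})=\infty\). In that case all its germs are definable in one polynomially
bounded o-minimal structure \cite[Theorem 1]{RSW}, which gives the following consequence.

\begin{corollary}\label{cor:DC}
Let \(C^M\) be quasianalytic. Every germ \(f\in C^M\) has the form \(g\circ h\), where \(g\) is a
polynomial and \(h\) is a germ of a homeomorphism of \((\R^n,0)\). The common zero set of finitely
many germs in \(C^M\) is ambient homeomorphic to a germ of a real algebraic set.
\end{corollary}

The obstacle is that the Weierstrass polynomials and iterated discriminants of \(\hat f\) exist only
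as formal series. We use them on a field where they converge, namely the completion \(\K\) of the
field of real Puiseux series. Popescu's nested approximation theorem replaces the whole finite
system of these series by an algebraic system satisfying the same identities. This yields a
homeomorphism of an infinitesimal neighborhood of the origin in \(\K^n\). It is definable in the
structure generated by all formal power series, which is o-minimal by work of Cluckers, Lipshitz,
and Robinson \cite{LR,CLR}.

That homeomorphism is made from divergent series and has no meaning over \(\R\). To return to \(\R\),
we put a second o-minimal structure on \(\K\), which is an elementary extension of the structure
generated by the smooth definable functions. We do not need the two structures to have a common
o-minimal expansion. It is enough that both define \(\hat f\) on an infinitesimal box, since a
triangulation constructed from \(\hat f\) alone is then available in both. Shiota's o-minimal
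Hauptvermutung \cite{Shi} converts the formal homeomorphism into a piecewise linear one between
such triangulations, and piecewise linear maps descend to \(\R\).

The same argument compares germs belonging to different structures.

\begin{theorem}\label{thm:formal}
Let \(f,f':(\R^n,0)\to(\R,0)\) be smooth germs definable in polynomially bounded o-minimal
structures \(\cR\) and \(\cR'\), respectively. Suppose that \(\hat f=u\cdot(\hat f'\circ\varphi)\)
for a formal automorphism \(\varphi\) and a formal series \(u\) with \(u(0)>0\). Then
\(f=f'\circ h\) for some germ of a homeomorphism \(h\) of \((\R^n,0)\).
\end{theorem}

This has content even when \(\hat f=\hat f'\), because distinct germs from different quasianalytic
classes can have the same Taylor series. It is false for arbitrary smooth germs
(Example~\ref{ex:flat}). We also deduce that every smooth definable map germ is topologically
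contact equivalent to a polynomial map (Corollary~\ref{cor:maps}), and that polynomial boundedness
is necessary in Theorem~\ref{thm:main} (Corollary~\ref{cor:dichotomy}).

Section~\ref{sec:approx} carries out the approximation of formal germs over \(\K\).
Section~\ref{sec:descent} constructs the second structure on \(\K\) and descends equivalences to
\(\R\). The main theorems and their corollaries are proved in Section~\ref{sec:proofs}, and
Section~\ref{sec:examples} contains examples and remaining questions.

\section{Approximation of formal germs}\label{sec:approx}

\subsection{Formal series as definable functions}

Let \(\K\) be the field of series \(\sum_{q\in\Q}c_qt^q\) with real coefficients that have only
finitely many nonzero terms below any given exponent. It is the \(t\)-adic completion of the field
of real Puiseux series. It is real closed, with \(t\) positive and infinitesimal, and the ring
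\(\R[t^{\Q}]\) of finite sums is dense in it. Let \(\m\) be the set of infinitesimals. For
\(r\in\Q_{>0}\), put \(B_r=[-t^r,t^r]^n\). The union of these boxes is the Cartesian power \(\m^n\).

Every \(F\in\R[[x_1,\ldots,x_n]]\) converges on \(\m^n\) and defines a continuous function there.
Evaluation respects sums, products, and substitution of series without constant term. On \(B_r\) we
have \(|F-F(0)|\le t^{r/2}\). In particular, a unit has the sign of its constant term throughout
\(\m^n\). Let \(\Kf\) be the expansion of the ordered field \(\K\) by the restrictions \(F|_{B_r}\),
for all \(n\), \(F\), and \(r\).

\begin{theorem}[Cluckers--Lipshitz--Robinson]\label{thm:CLR}
The structure \(\Kf\) is o-minimal.
\end{theorem}

More precisely, \cite[\S2]{CLR} proves o-minimality of the expansion of \(\K\) by the restrictions
to \([-1,1]^n\) of all series \(\sum_it^{q_i}\phi_i(\xi)\), where \(q_i\to\infty\) and the
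\(\phi_i\) are real power series converging on a common polydisc of radius greater than one. The
series \(F(t^r\xi)\) has this form, with polynomial \(\phi_i\). The corresponding theorem for the
uncompleted Puiseux field is due to Lipshitz and Robinson \cite{LR}.

\begin{definition}
Let \(F=(F_1,\ldots,F_s)\) and \(G=(G_1,\ldots,G_s)\) be tuples of formal series without constant
term. We write \(F\sim G\) if there is a \(\Kf\)-definable homeomorphism \(h\) between open
neighborhoods of the origin in \(\m^n\), with \(h(0)=0\) and \(\sgn F_j=\sgn(G_j\circ h)\) for all
\(j\).
\end{definition}

This is an equivalence relation. By the properties of evaluation listed above,
\begin{equation}\label{eq:contact}
 F_j=u_j\cdot(G_j\circ\varphi)\ \text{ for all }j\quad\Longrightarrow\quad F\sim G
\end{equation}
whenever \(\varphi\) is a formal automorphism and \(u_j(0)>0\) for all \(j\).

\subsection{Sign tables}

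Fix positive integers \(d_1,\ldots,d_p\), with \(p\ge1\), and let \(d\) be their maximum. A point
\(a\) of \(A=\R^{d_1+\cdots+d_p}\) lists the nonleading coefficients of monic polynomials
\(P_1(a;y),\ldots,P_p(a;y)\) of these degrees. Let \(\cD_a\) be the indexed family of derivatives
\(P_j^{(l)}(a;\cdot)\), for \(0\le l<d_j\). Let \(\xi_1<\cdots<\xi_m\) be all the real roots of its
members. Since the family contains a linear polynomial, \(m\ge1\). The \emph{sign table} of \(a\)
is the ordered list of the sign vectors of \(\cD_a\) at these \(m\) points and on the \(m+1\)
complementary intervals.

There are finitely many sign tables, and each occurs on a semialgebraic subset of \(A\). Hence there
is a finite set \(\cS\) of polynomials on \(A\) whose signs determine the sign table. Let
\(E\subset A\times A\) be the set of pairs with the same table. For \((a,b)\in E\), with roots
\(\xi_i\) and \(\eta_i\), let \(\psi(a,b,\cdot)\) be the increasing homeomorphism of \(\R\) that
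sends \(\xi_i\) to \(\eta_i\), is affine between consecutive roots, and is a translation on each
of the two unbounded intervals. Its inverse is \(\psi(b,a,\cdot)\). It carries the sign vector of
\(\cD_a\) at each point to that of \(\cD_b\).

\begin{lemma}\label{lem:table}
The semialgebraic function \(\psi:E\times\R\to\R\) is continuous. If all coordinates of \(a\) and
\(b\) have absolute value at most \(\varepsilon\le1\), then
\begin{equation}\label{eq:psi}
 |\psi(a,b,y)-y|\le4\varepsilon^{1/d}.
\end{equation}
\end{lemma}
\begin{proof}
After normalization, each member of \(\cD_a\) or \(\cD_b\) is monic of degree at most \(d\), with
its other coefficients bounded by \(\varepsilon\). Its roots are therefore bounded by
\(2\varepsilon^{1/d}\). Since \(\psi(a,b,y)-y\) is a convex combination of the numbers
\(\eta_i-\xi_i\), this proves \eqref{eq:psi}.

For continuity, let \((a_\nu,b_\nu,y_\nu)\to(a,b,y)\) in \(E\times\R\). It suffices to find a
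subsequence along which the values of \(\psi\) tend to \(\psi(a,b,y)\). We may assume that the
\(a_\nu\) all have the same sign table, and that the roots \(\xi_{i,\nu}\) and \(\eta_{i,\nu}\)
converge to limits \(\xi_i^*\) and \(\eta_i^*\). Each \(\xi_i^*\) is a root of a member of
\(\cD_a\). Conversely, every real root of a member of \(\cD_a\) is a simple root of some member.
Simple real roots persist under perturbation, so every such root is one of the \(\xi_i^*\).

We claim that \(\psi(a,b,\xi_i^*)=\eta_i^*\). Let \(\sigma=(\sigma_{jl})\) be the common sign
vector at \(\xi_{i,\nu}\) and \(\eta_{i,\nu}\), and put
\[
 I=\bigl\{z\in\R:\sgn P_j^{(l)}(b;z)\in\{0,\sigma_{jl}\}\text{ for all }j,l\bigr\}.
\]
Both \(\eta_i^*\) and \(\psi(a,b,\xi_i^*)\) belong to \(I\). As in Thom's lemma, \(I\) is convex.
Indeed, for fixed \(j\), suppose that the conditions on the derivatives of order at least \(l\)
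define a convex set. Then \(P_j^{(l-1)}\) is monotone on that set, so imposing its condition again
gives a convex set. The induction starts with the linear polynomial \(P_j^{(d_j-1)}\). On the other
hand, some \(\sigma_{jl}\) is zero, so \(I\) is finite. Thus \(I\) is a point, proving the claim.

Passing to a further subsequence, suppose that \(y_\nu\in[\xi_{i,\nu},\xi_{i+1,\nu}]\) for a fixed
\(i\). If \(\xi_i^*=\xi_{i+1}^*\), the claim gives \(\eta_i^*=\eta_{i+1}^*=\psi(a,b,y)\), and the
values \(\psi(a_\nu,b_\nu,y_\nu)\) are squeezed to this limit. Otherwise \(\xi_i^*\) and
\(\xi_{i+1}^*\) are consecutive roots for \(a\), and the affine formulas converge to the affine
formula for \(\psi(a,b,\cdot)\). The same applies to the translations if \(y_\nu\) stays in one of
the unbounded intervals.
\end{proof}

By the Tarski--Seidenberg principle, the stated properties of \(\cS\) and \(\psi\) remain true after
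extension to \(\K\).

\subsection{Simultaneous algebraic approximation}

We use the following consequence of general N\'eron desingularization; see \cite{Pop},
\cite[\S11]{Spi}, and \cite[\S2]{BPR}.

\begin{theorem}[Nested approximation]\label{thm:nested}
Let \(\hat y=(\hat y_1,\ldots,\hat y_N)\) be a formal solution of a finite system of equations in
\(\R[x_1,\ldots,x_n,y_1,\ldots,y_N]\), with \(\hat y_j\in\R[[x_1,\ldots,x_{n_j}]]\) for some
\(n_j\le n\). For every \(k\), there is a solution \(y\) in algebraic power series such that
\(y_j\in\R[[x_1,\ldots,x_{n_j}]]\) and \(y\equiv\hat y\) modulo \((x)^{k+1}\).
\end{theorem}

The next proposition follows the scheme of \cite{Mos,BPR}. We replace discriminants and
equisingular deformations by sign tables, so that the homeomorphism is given by a finite formula
that makes sense over \(\K\).

\begin{proposition}\label{prop:nash}
Let \(F\) be a tuple of formal series without constant term, and let \(k\ge1\). There is a tuple
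\(G\) of algebraic power series with \(G\equiv F\) modulo \((x)^{k+1}\) and \(F\sim G\).
\end{proposition}
\begin{proof}
\step{Step 1. Construct a finite system of Weierstrass polynomials.}
By descending induction on \(i\), we construct finite indexed families
\(\cF_i\subset\R[[x_1,\ldots,x_i]]\), starting from \(\cF_n=F\). Suppose that \(\cF_i\) is given and
\(i\ge1\). After a real linear change of \(x_1,\ldots,x_i\), formal Weierstrass preparation writes
each nonzero \(D\in\cF_i\) as \(u_DP_D\). Here \(u_D\in\R[[x_1,\ldots,x_i]]\) is a unit and \(P_D\)
is a distinguished polynomial in \(x_i\), possibly equal to \(1\).

Consider the list consisting of the nonconstant \(P_D\) and the polynomial \(x_i\); the latter is
included only to make the list nonempty. Let \(a_i\) be its vector of nonleading coefficients. The
entries of \(a_i\) lie in \(\R[[x_1,\ldots,x_{i-1}]]\) and vanish at the origin. Let \(\cS_i\) and
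\(\psi_i\) be the polynomials and the function attached to the degrees of this list, and put
\[
 \cF_{i-1}=\bigl(S(a_i)\bigr)_{S\in\cS_i}.
\]
The later coordinate changes involve only \(x_1,\ldots,x_{i-1}\), so they preserve the form of all
these identities. The conclusion of the proposition is invariant under real linear coordinate
changes, and we work in the final coordinates. Note that \(a_1=0\).

\step{Step 2. Approximate the entire system.}
Write \(P_D=P_D(a_i;x_i)\). For \(1\le i<n\) and \(D=S(a_{i+1})\in\cF_i\), we have the identity
\begin{equation}\label{eq:system}
 S(a_{i+1})=
 \begin{cases}
 u_D\,P_D(a_i;x_i)&\text{if }D\ne0,\\
 0&\text{if }D=0.
 \end{cases}
\end{equation}
Regard these as polynomial equations whose unknowns are all the \(a_i\) and all the \(u_D\),
including the units attached to \(\cF_n\). Theorem~\ref{thm:nested} gives an algebraic solution
\(b_i,v_D\) that involves the same variables and is congruent to \(a_i,u_D\) modulo \((x)^{k+1}\).
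In particular, \(b_i(0)=0\), \(b_1=0\), and \(v_D(0)=u_D(0)\).

For \(D\in\cF_i\) and \(i\ge1\), put \(D^*=v_DP_D(b_i;x_i)\) if \(D\ne0\), and \(D^*=0\)
otherwise. For the real constants \(D\in\cF_0\), put \(D^*=D\). Then
\begin{equation}\label{eq:star}
 \bigl(S(a_i)\bigr)^*=S(b_i)\qquad(S\in\cS_i,\ 1\le i\le n).
\end{equation}
Set \(G_j=F_j^*\). These series are algebraic and have the required jets.

\step{Step 3. Construct the homeomorphism over \(\K\).}
By ascending induction on \(i\), we construct homeomorphisms \(h_i:\m^i\to\m^i\) fixing the origin
such that:
\begin{enumerate}
\item \(\sgn D=\sgn(D^*\circ h_i)\) for every \(D\in\cF_i\);
\item on every box \(B_r\), both \(h_i\) and \(h_i^{-1}\) are definable in \(\Kf\) and take values
in some box \(B_{r'}\).
\end{enumerate}
The case \(i=0\) is trivial. Suppose that \(h_{i-1}\) is given, and let \(x'\in\m^{i-1}\). By (i)
and \eqref{eq:star}, the polynomials in \(\cS_i\) have the same signs at \(a_i(x')\) and at
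\(b_i(h_{i-1}(x'))\). These two coefficient vectors therefore have the same sign table, and we may
define
\[
 h_i(x',y)=\Bigl(h_{i-1}(x'),\ \psi_i\bigl(a_i(x'),b_i(h_{i-1}(x')),y\bigr)\Bigr).
\]
This map is continuous by Lemma~\ref{lem:table}. Since \(a_i\) and \(b_i\) have no constant terms,
\eqref{eq:psi} shows that it fixes the origin and sends each box into a box. Its restriction to a
box is definable. The same formula with \(a_i,b_i\) interchanged and \(h_{i-1}\) inverted gives its
inverse, so (ii) holds. The function \(\psi_i\) preserves the signs of the polynomials \(P_D\), and
the units \(u_D,v_D\) have the same constant sign on \(\m^i\). This proves (i). Restricting \(h_n\)
to the interior of \(B_1\) gives \(F\sim G\).
\end{proof}

The passage from algebraic series to polynomials is due to Bochnak and Kucharz \cite{BK}. We
include the argument in order to keep track of jets.

\begin{proposition}\label{prop:poly}
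In Proposition~\ref{prop:nash}, the tuple \(G\) can be chosen to consist of polynomials.
\end{proposition}
\begin{proof}
Let \(G\) be the algebraic tuple already constructed, and set aside its zero entries. The ring of
algebraic power series is the henselization of \(\R[x]_{(x)}\). Hence the \(G_j\) are the germs of
nonzero regular functions on a smooth integral affine \(\R\)-variety \(X\) of dimension \(n\), at a
real point \(o\). Embed \(X\) as a closed subvariety of \(\mathbb A^N\), with \(o\) at the origin.
The zero set \(Z\) of \(\prod_jG_j\) has dimension at most \(n-1\), so the closed cone over \(Z\)
has dimension at most \(n\). A general real linear projection \(\pi:X\to\mathbb A^n\) is therefore
finite, is \'etale at \(o\), and has no zero on \(Z(\C)\) other than \(o\). It is flat because \(X\)
is smooth.

Let \(p_j\) be the norm of \(G_j\) under \(\pi\); it is a polynomial. Over the henselization of
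\(\mathbb A^n\) at the origin, the coordinate ring of \(X\) splits as a product of local rings
indexed by the closed fiber. The factor at \(o\) has rank one, and \(G_j\) is a unit in every other
factor. Thus, near \(o\),
\[
 G_j=w_j\cdot(p_j\circ\pi)
\]
for a unit \(w_j\), where \(\pi\) is now viewed as a formal automorphism in the coordinates \(x\).
Let \(\tilde w_j\) and \(\tilde\pi\) be the Taylor polynomials of order \(k\) of \(w_j\) and
\(\pi\), and put \(g_j=\tilde w_j\cdot(p_j\circ\tilde\pi)\). This polynomial has the same \(k\)-jet
as \(G_j\). It is the product of \(G_j\circ\pi^{-1}\circ\tilde\pi\) and a unit with constant term
\(1\). Hence \(g\sim G\sim F\) by \eqref{eq:contact}.
\end{proof}

\section{Descent to the real field}\label{sec:descent}

\subsection{A second o-minimal structure}

Let \(\cR\) be polynomially bounded. For a compact box \(B\subset\R^n\), let \(\cC_B\) be the
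algebra of restrictions to \(B\) of \(C^\infty\) definable functions on open neighborhoods of
\(B\). Let \(\cR_0\) be the expansion of the real field by all these functions. It is a reduct of
\(\cR\), so it is o-minimal and polynomially bounded. Every smooth \(\cR\)-definable germ is
definable in \(\cR_0\).

The algebras \(\cC_B\) contain the coordinates and are stable under restriction, extension to a
slightly larger box, composition, and partial differentiation. Their germs are stable under taking
implicit functions. By Miller's theorem, such a germ vanishes if its Taylor series does
\cite{Mil95}. Consequently, if \(\hat f\) is divisible by \(x_i\), then \(f\) vanishes on
\(x_i=0\), and \(f/x_i\) extends to a smooth definable germ. These are the axioms of
\cite[\S3]{RSW}. We may therefore use the curve selection lemma of \cite[\S5]{RSW}: if
\(A\subset\R^n\) is definable in \(\cR_0\) and \(0\in\overline A\setminus A\), then there is a
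smooth definable germ \(\gamma:(\R,0)\to(\R^n,0)\) with \(\gamma(\tau)\in A\) for all small
\(\tau>0\).

\begin{proposition}\label{prop:completion}
The ordered field \(\K\) carries the structure of an elementary extension \(\K_{\cR}\) of
\(\cR_0\). For every smooth \(\cR\)-definable germ \(f\), the extension of \(f\) to \(\K_{\cR}\)
agrees with \(\hat f\) on \(\m^n\).
\end{proposition}

For restricted analytic functions, power series models go back to \cite{DMM}. The proof below uses
the standard fact that an o-minimal structure extends to the completion of its underlying field.

\begin{proof}
Call a real closed field \(L\supset\R[t^{\Q}]\) \emph{admissible} if its order extends that of
\(\R[t^{\Q}]\) and if, for every \(c\in L\) and every \(N\), there is \(p\in\R[t^{\Q}]\) with
\(|c-p|<t^N\). Sending \(c\) to the limit of these approximations defines an ordered field
embedding \(L\to\K\). It is the only such embedding over \(\R[t^{\Q}]\).

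\step{Step 1. Find an admissible elementary extension.}
Let \(H\) be the field of germs at \(0^+\) of functions definable in \(\cR_0\), with \(t\) the germ
of the identity. By o-minimality and definable choice, it is an elementary extension of \(\cR_0\).
We show that it is admissible. Let \(\phi\in H\). After multiplying by a power of \(t\), we may
assume that \(\phi\) tends to zero. Curve selection applied to its graph gives smooth definable
germs \(\gamma_1,\gamma_2\), vanishing at zero, such that \(\gamma_1(\tau)>0\) and
\(\phi(\gamma_1(\tau))=\gamma_2(\tau)\) for small \(\tau>0\). The germ \(\gamma_1\) has finite order
\(e\), so it is the \(e\)-th power of an increasing smooth coordinate. Therefore
\(\phi(t)=\gamma(t^{1/e})\) for a smooth germ \(\gamma\). Taylor's formula for \(\gamma\) supplies
the required approximations.

\step{Step 2. Pass to the completion.}
Consider subfields of \(\K\) containing \(\R[t^{\Q}]\) and equipped with the structure of an
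elementary extension of \(\cR_0\), ordered by elementary inclusion. By Step 1 and Zorn's lemma,
there is a maximal one, say \(L\). Suppose that \(a\in\K\setminus L\). Choose an element \(a'\) of
an elementary extension of \(L\) that realizes the cut of \(a\) over \(L\). The definable closure
\(L'\) of \(L\cup\{a'\}\) is an elementary extension of \(L\). Each of its elements has the form
\(\phi(a')\) for a definable function \(\phi:L\to L\).

The function \(\phi\) is \(C^1\) outside a finite subset of \(L\) \cite[Chapter 7]{Dri}. As \(L\)
is dense in \(\K\), there are \(c<a<c'\), with \(c,c'\in L\), such that \(\phi\) is \(C^1\) on a
neighborhood of \([c,c']\). Its derivative is bounded on \([c,c']\) by some \(C\in L\). The mean
value theorem gives
\[
 |\phi(a')-\phi(p)|\le C\,|a'-p|\qquad\bigl(p\in\R[t^{\Q}]\cap[c,c']\bigr).
\]
By taking \(p\) close to \(a\), we can make the right-hand side smaller than any given power of
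\(t\). Since \(\phi(p)\in L\), the field \(L'\) is admissible. Its embedding in \(\K\) is the
identity on \(L\) and sends \(a'\) to \(a\), contradicting maximality. Thus \(L=\K\).

\step{Step 3. Identify the extension of a smooth germ.}
Let \(T_N\) be the Taylor polynomial of \(f\) of order \(N\). There is a real constant \(C_N\) such
that \(|f(x)-T_N(x)|\le C_N|x|^{N+1}\) on a real neighborhood of the origin. This inequality remains
true in \(\K_{\cR}\). For \(x\in\m^n\), its right-hand side tends to zero in \(\K\) as
\(N\to\infty\), whatever the growth of the real numbers \(C_N\). Hence \(f(x)=\hat f(x)\).
\end{proof}

\subsection{Polyhedral models}

Let \(R\supset\R\) be a real closed field. A \emph{polyhedron} over \(R\) is a finite union of
closed simplices in some \(R^N\). We abbreviate piecewise linear to PL. A \emph{marked polyhedron}
is a polyhedron \(X\) with a base point \(v\) and subpolyhedra \(X_j^+,X_j^-\), for \(1\le j\le s\).
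A \emph{local isomorphism} of marked polyhedra is a homeomorphism between open neighborhoods of the
base points that respects the base points and all the markings.

We use two results, valid in every o-minimal expansion of \(R\). The first is triangulation
\cite[Theorems 4.4 and 4.5]{Cos}. A closed bounded definable set is definably homeomorphic to a
finite simplicial complex, in such a way that finitely many prescribed definable subsets become
unions of open simplices. One can also arrange that one prescribed continuous definable function
becomes affine on every simplex. The second is the following theorem \cite[Theorem 1.1]{Shi}.

\begin{theorem}[Shiota]\label{thm:shiota}
Two polyhedra over \(R\) that are definably homeomorphic in some o-minimal expansion of \(R\) are
PL homeomorphic.
\end{theorem}

\begin{lemma}\label{lem:local}
Let \(X,X'\) be marked polyhedra over \(\R\). Suppose that their extensions \(X_R,X'_R\) admit a
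local isomorphism definable in some o-minimal expansion of \(R\). Then \(X\) and \(X'\) admit a PL
local isomorphism over \(\R\).
\end{lemma}
\begin{proof}
\step{Step 1. Add subpolyhedra to Theorem~\ref{thm:shiota}.}
Let \(Y\to Y'\) be a definable homeomorphism of polyhedra of dimension at most \(e\), taking
subpolyhedra \(Y_1,\ldots,Y_q\) onto \(Y'_1,\ldots,Y'_q\). We show that it can be replaced by a PL
homeomorphism with the same property. Enlarging the lists, assume that \(Y_1=Y_2=Y\). Choose cubes
\(C_i\) of dimension \(i(e+1)\) that contain the origin and lie in complementary coordinate
subspaces. Put \(T_i=Y_i\times C_i\) and \(T=\bigcup_iT_i\), and define \(T'_i,T'\) in the same way.

At each point of \(T_i\), the local dimension of \(T_i\) lies in
\(J_i=[i(e+1),\,i(e+1)+e]\). These intervals are disjoint, and distinct \(T_i\) meet only inside
\(Y\times\{0\}\). It follows that \(T_i\) is the closure of the set of points at which the local
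dimension of \(T\) lies in \(J_i\). The polyhedra \(T\) and \(T'\) are definably homeomorphic, so
Theorem~\ref{thm:shiota} gives a PL homeomorphism between them. It preserves local dimension and
therefore takes \(T_i\) onto \(T'_i\). Since \(T_1\cap T_i=Y_i\times\{0\}\) for \(i\ge2\), its
restriction to \(T_1\cap T_2\) has the required property.

\step{Step 2. Localize.}
Let \(\theta\) be the given local isomorphism, and let \(v,v'\) be the base points. Choose a
polyhedral neighborhood \(N\) of \(v\) in the domain of \(\theta\), and a polyhedral neighborhood
\(N'\subset\theta(N)\) of \(v'\). Triangulate the closed bounded set \(\theta(N)\) compatibly with
\(N'\), the point \(v'\), and the markings. We obtain a marked polyhedron \(W\) and a subpolyhedron
\(W'\) that is a neighborhood of its base point. As marked polyhedra, \(W\) is definably
homeomorphic to \(N\), and \(W'\) to \(N'\). Apply Step 1 to both homeomorphisms, counting the base
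point among the subpolyhedra. Composing the results near the base point gives a PL local
isomorphism between \(X_R\) and \(X'_R\).

\step{Step 3. Descend.}
Restrict this map to a polyhedral neighborhood of \(v\). Its graph is then a union of finitely many
simplices. Fix their number and dimensions. The existence of vertices for which such a union is the
graph of a homeomorphism between neighborhoods of the base points, respecting all the data, is a
sentence in the language of ordered fields with real parameters. It holds in \(R\), and hence in
\(\R\).
\end{proof}

Let \(f=(f_1,\ldots,f_s)\) be a tuple of continuous definable germs at the origin of \(R^n\). A
marked polyhedron \(X\) over \(\R\) is a \emph{model} of \(f\) in the given structure if there is a
germ of a definable homeomorphism \((X_R,v)\to(R^n,0)\) taking \((X_j^\pm)_R\) onto
\(\{\pm f_j\ge0\}\) for every \(j\).

\begin{lemma}\label{lem:common}
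Let \(f\) be a tuple of smooth germs definable in a polynomially bounded structure \(\cR\). There is
a marked polyhedron that is both a model of \(f\) in \(\cR\) and a model of \(\hat f\) in \(\Kf\).
\end{lemma}
\begin{proof}
Let \(\K_f\) be the expansion of the ordered field \(\K\) by the functions \(\hat f_j|_{B_1}\).
Every set definable in \(\K_f\) is definable in \(\Kf\). By Proposition~\ref{prop:completion}, it
is also definable in \(\K_{\cR}\). In particular, \(\K_f\) is o-minimal. Triangulate \(B_1\) in
\(\K_f\), compatibly with the origin and the closed sets \(\{\pm\hat f_j\ge0\}\). Realize the
resulting complex as a subcomplex of a standard simplex. This gives a marked polyhedron \(X\) over
\(\R\) and a homeomorphism \(\Phi:X_{\K}\to B_1\), definable in \(\K_f\). Thus \(X\) is a model of
\(\hat f\) in \(\Kf\).

Fix an \(\cR_0\)-definable representative of \(f\) on \([-\varepsilon_0,\varepsilon_0]^n\). Choose a
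formula \(\chi(\cdot,\cdot,c)\) in the language of \(\cR_0\), with parameters \(c\) in \(\K\), that
defines the graph of \(\Phi\) in \(\K_{\cR}\). Consider the following sentence: there exist \(c\)
and \(0<\varepsilon<\varepsilon_0\) such that \(\chi(\cdot,\cdot,c)\) defines a homeomorphism from
\(X\) onto \([-\varepsilon,\varepsilon]^n\) sending \(v\) to the origin and \(X_j^\pm\) onto the
part of this box where \(\pm f_j\ge0\). It holds in \(\K_{\cR}\), with \(\varepsilon=t\).
It therefore holds in \(\cR_0\), and \(X\) is a model of \(f\) in \(\cR\).
\end{proof}

\subsection{From signs to functions}

\begin{theorem}\label{thm:compare}
Let \(f\) and \(f'\) be \(s\)-tuples of smooth germs \((\R^n,0)\to(\R,0)\), definable in
polynomially bounded structures \(\cR\) and \(\cR'\), respectively. If \(\hat f\sim\hat f'\), there
is a germ of a homeomorphism \(h\) of \((\R^n,0)\) such that
\[
 f_1=f'_1\circ h,\qquad\sgn f_j=\sgn(f'_j\circ h)\quad(1\le j\le s).
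\]
If \(\cR=\cR'\), then \(h\) can be chosen definable.
\end{theorem}
\begin{proof}
\step{Step 1. Compare the models.}
Let \(X\) and \(X'\) be given by Lemma~\ref{lem:common} for \(f\) and \(f'\). The relation
\(\hat f\sim\hat f'\) gives a local isomorphism between \(X_{\K}\) and \(X'_{\K}\), definable in
\(\Kf\). By Theorem~\ref{thm:CLR} and Lemma~\ref{lem:local}, there is a PL local isomorphism between
\(X\) and \(X'\) over \(\R\).

\step{Step 2. Triangulate the first functions.}
In \(\cR\), triangulate \(f_1\) on a small closed box, compatibly with the origin and the sets
\(\{\pm f_j\ge0\}\). We obtain a model \(Y\) of \(f\), with a homeomorphism germ
\(\Phi:(Y,v)\to(\R^n,0)\) for which \(f_1\circ\Phi\) is PL. Construct \(Y'\) and \(\Phi'\) in the
same way in \(\cR'\). Lemma~\ref{lem:local}, with \(R=\R\), gives PL local isomorphisms between
\(Y\) and \(X\) and between \(Y'\) and \(X'\). Together with Step 1, they give a PL local
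isomorphism \(\theta\) from \(Y\) to \(Y'\). The two PL germs
\[
 \phi=f_1\circ\Phi,\qquad\phi'=f'_1\circ\Phi'\circ\theta
\]
on \((Y,v)\) vanish at \(v\) and have the same sign at every point.

\step{Step 3. Rescale the edges at the base point.}
Triangulate a small neighborhood of \(v\) as a cone with vertex \(v\), so that the markings are
subcomplexes and \(\phi,\phi'\) are affine on each simplex. For a vertex \(w\ne v\), put
\(c_w=\phi(w)/\phi'(w)\) if \(\phi(w)\ne0\), and \(c_w=1\) otherwise. Then \(c_w>0\) and
\(c_w\phi'(w)=\phi(w)\). On a simplex with vertices \(v,w_1,\ldots,w_m\), and for small
\(\lambda_i\ge0\), define
\[
 \kappa\Bigl(v+\sum_i\lambda_i(w_i-v)\Bigr)=v+\sum_ic_{w_i}\lambda_i(w_i-v).
\]
These formulas agree on common faces. They define a PL local automorphism of \(Y\) that preserves
the markings and satisfies \(\phi'\circ\kappa=\phi\). The germ
\(h=\Phi'\circ\theta\circ\kappa\circ\Phi^{-1}\) has the required properties. It is definable when
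\(\Phi\) and \(\Phi'\) are definable in the same structure.
\end{proof}

\section{Topological algebraicity}\label{sec:proofs}

\subsection{Functions and sets}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:poly}, applied to \(\hat f\), gives a tuple \(g\) of polynomials with the same
\(k\)-jet as \(f\) and with \(\hat f\sim g\). Polynomials are smooth and definable in \(\cR\).
Theorem~\ref{thm:compare}, with \(f'=g\) and \(\cR'=\cR\), gives \eqref{eq:main}.
\end{proof}

Corollary~\ref{cor:DC} follows. For the assertion about functions, apply the theorem to \(f-f(0)\).
For the assertion about sets, the sign conditions in \eqref{eq:main} show that \(h\) takes the
common zero set of the \(f_j\) onto that of the \(g_j\).

\begin{proof}[Proof of Theorem~\ref{thm:formal}]
By \eqref{eq:contact}, the hypothesis gives \(\hat f\sim\hat f'\). Apply
Theorem~\ref{thm:compare} with \(s=1\).
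\end{proof}

\begin{corollary}\label{cor:dichotomy}
An o-minimal expansion of the real field is polynomially bounded if and only if every smooth
definable function germ is topologically equivalent to a polynomial germ.
\end{corollary}
\begin{proof}
One implication is Theorem~\ref{thm:main}. If the structure is not polynomially bounded, it defines
the exponential function \cite{Mil94}. The function equal to \(e^{-1/x}\) for \(x>0\) and to zero
for \(x\le0\) is then smooth and definable. Its zero set is a half-line, whereas a polynomial in one
variable vanishes either identically or at finitely many points.
\end{proof}

Theorem~\ref{thm:main} applies at every point of the zero set of a smooth definable function. Hence
such a set satisfies every local topological condition satisfied by all real algebraic sets. This
includes Sullivan's condition \cite{Sul} and the conditions of McCrory and Parusi\'nski \cite{MP}.

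\subsection{Map germs}

Two germs \(f,g:(\R^n,0)\to(\R^s,0)\) are \emph{topologically contact equivalent} if there is a germ
of a homeomorphism of \((\R^n\times\R^s,0)\), of the form \((x,y)\mapsto(h(x),\Theta(x,y))\) with
\(h\) a homeomorphism and \(\Theta(x,0)=0\), that takes the graph of \(f\) to the graph of \(g\).

\begin{corollary}\label{cor:maps}
Every smooth map germ \(f:(\R^n,0)\to(\R^s,0)\) definable in a polynomially bounded o-minimal
structure is topologically contact equivalent to a polynomial map germ.
\end{corollary}
\begin{proof}
For real numbers \(a,b\) of the same sign, let \(\omega(a,b,\cdot)\) be the increasing homeomorphism
of \(\R\) that fixes \(0\), sends \(a\) to \(b\), is linear between \(0\) and \(a\), and is a
translation on each remaining half-line. For \(a=b=0\), it is the identity. Since
\(|\omega(a,b,y)-y|\le|a-b|\), the function \(\omega\) is continuous on its domain, including at
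\(a=b=0\). The inverse of \(\omega(a,b,\cdot)\) is \(\omega(b,a,\cdot)\). With \(g\) and \(h\) as
in Theorem~\ref{thm:main}, put \(\Theta_j(x,y)=\omega(f_j(x),g_j(h(x)),y_j)\).
\end{proof}

Contact equivalence cannot be replaced here by right--left equivalence, even for analytic maps;
see the examples in \cite{BPR}.

\section{Examples and further remarks}\label{sec:examples}

\subsection{Divergent moduli and flat perturbations}

The following variant of Whitney's example \cite{Whi} shows that Theorem~\ref{thm:main} cannot be
reduced to the analytic case by a smooth change of coordinates.

\begin{example}
Let \(\gamma\) be a germ of one variable in a quasianalytic Denjoy--Carleman class, with
\(\gamma(0)=4\) and \(\hat\gamma\) divergent. Put
\[
 f=xy(y-x)\bigl(y-(3+z)x\bigr)\bigl(y-\gamma(z)x\bigr).
\]
Its zero set consists of five smooth surfaces through the \(z\)-axis. Suppose that a formal change
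of coordinates and multiplication by a unit made \(\hat f\) convergent. Irreducible convergent
series remain irreducible in the completion, so the five surfaces would become analytic, as would
their common curve. Let \(w\) be an analytic parameter on that curve; then \(z=z(w)\) for an
invertible formal series. The cross-ratios of the tangent planes along the curve are convergent
series in \(w\). Two of them are \(3+z(w)\) and \(\hat\gamma(z(w))\). The first shows that \(z(w)\)
converges, and the second then shows that \(\hat\gamma\) converges, a contradiction.
\end{example}

\begin{example}\label{ex:flat}
The smooth germs \(x^2\) and \(x^2+e^{-1/y^2}\) on \((\R^2,0)\) have the same Taylor series, but
their zero sets are a line and a point. Both are definable in the real exponential field. Thus
polynomial boundedness is needed in Theorem~\ref{thm:formal}.

On the other hand, by a theorem of Mandelbrojt, every smooth function on a compact box is a sum of
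two functions belonging to suitable quasianalytic Denjoy--Carleman classes; see
\cite[Theorem 2]{RSW}. Applied to a nonzero flat germ, this produces distinct quasianalytic germs
\(f,f'\) with \(\hat f=\hat f'\). No polynomially bounded structure defines both of them, yet
Theorem~\ref{thm:formal} shows that they are topologically equivalent.
\end{example}

\subsection{Further questions}

The homeomorphism in Proposition~\ref{prop:nash} is explicit, but there is no general principle
transferring statements from \(\Kf\) to \(\R\). Hrushovski and Peterzil showed that the structure of
Lipshitz and Robinson satisfies a sentence that holds in no o-minimal expansion of the real field
\cite{HP}. Our descent through polyhedra retains the topology and the definability of \(h\), but
loses its metric properties. In particular, we do not prove that \(h\) can be chosen tangent to the
identity, as in the analytic results of \cite{BKPR}.

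The method is also local, since a formal series converges only on the infinitesimal neighborhood of
one point. It does not decide whether a quasianalytic function on a compact manifold is globally
topologically equivalent to a Nash function.

\end{document}
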